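# Entropy Solutions of Isothermal Elastodynamics from the Anharmonic Chain with Physical Viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the equations of one-dimensional isothermal elastodynamics, beyond the formation of shocks, from a chain of anharmonic oscillators in which friction and noise act on the momenta only. For a chain of $n$ particles with friction coefficient $\sqrt n\ll\sigma\ll n$, the block averages are strongly compact, and every limit point is a finite-energy weak solution satisfying the local entropy inequality almost surely. Earlier derivations in the shock regime added an artificial noise to the stretches, imposed a genuine nonlinearity condition, and did not give the local entropy inequality. The proof uses stochastic compensated compactness in $L^p$. Its new ingredients are a hypocoercive estimate that is uniform in $n$, a reduction theorem for Young measures with unbounded support that allows arbitrary inflection points, and a pathwise description of the non-equilibrium stress.

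## 1. Introduction

This paper studies the large-scale motion of a periodic chain of $n$ oscillators at temperature one:

$$
\begin{cases}
dr_j=(p_{j+1}-p_j)\,d\mathsf t,\\
dp_j=\big(V'(r_j)-V'(r_{j-1})\big)d\mathsf t+\sigma(p_{j+1}-2p_j+p_{j-1})\,d\mathsf t+\sqrt{2\sigma}\,(dB_{j-1}-dB_j).
\end{cases}\tag{1.1}
$$

Here $j\in\mathbb Z/n\mathbb Z$, $p_j$ is a momentum, $r_j$ is the stretch of a spring with potential $V$, and the $B_j$ are independent Brownian motions. These are Newton's equations with friction between neighbours and the matching thermal force. In the variables $x=j/n$ and $t=\mathsf t/n$, the expected limit is the $p$-system

$$
\partial_tr-\partial_xp=0,\qquad \partial_tp-\partial_x\tau(r)=0,\qquad x\in\mathbb T=\mathbb R/\mathbb Z. \tag{1.2}
$$

The function $\tau$ is the thermodynamic tension. It is an equilibrium average of $V'$, so deriving (1.2) requires proving local equilibrium.

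While the macroscopic solution is smooth, such limits follow from the relative entropy method; see Yau [Y], Olla–Varadhan–Yau [OVY], and Braxmeier-Even–Olla [BO]. To pass beyond shocks, Fritz [F04] introduced compensated compactness into the theory of hydrodynamic limits, and Fritz–Tóth [FT] used it to derive the Leroux system. System (1.2) was derived in the shock regime by Fritz [F11], and with boundary tension by Marchesani–Olla [MO18, MO21]. These works take $\sqrt n\ll\sigma\ll n$, as we do.

The results of [F11, MO18, MO21] do not concern (1.1) itself. They add a diffusion and a noise to the equation for $r_j$, so that the momenta are no longer the velocities of the particles. They rely on the reduction theorems of Shearer [Sh] and Serre–Shearer [SS], which require $\tau$ to have at most one inflection point. The admissibility condition obtained in [MO21] is a Clausius inequality for the total free energy. The case of physical viscosity (1.1) and the local entropy inequality were both left open; see [F11, F12].

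We settle these two questions in Theorem 2.1, with no condition on the sign of $\tau''$. We follow the stochastic compensated compactness framework in $L^p$ of Chen–Huang–Wang [CHW], which was developed for the randomly forced isentropic Euler equations and extends the deterministic framework of Chen–Perepelitsa [CP]. Moment bounds replace invariant regions, the div-curl lemma is applied pathwise after a Skorokhod representation, and the Young measure is reduced without a bound on its support. From [CHW] we also take the idea of reaching the local energy inequality through truncated entropies. Three difficulties arise for (1.1).

(i) *The dissipation controls no derivative in the stretches.* We recover the Fisher information of the modes of $r$ with wavelength below $\sigma$ by a hypocoercive estimate, in the manner of Hérau [H] and Villani [V]. Entropic hypocoercivity was used for a chain with Langevin thermostats by Letizia–Olla [LO]. Here momentum is conserved, and the estimate has to be localized in frequency. The long waves are treated by a two-scale decomposition related to [GOVW] and an estimate of Kanel's type [Kn, SS, CP].

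(ii) *The Young measure has unbounded support, and $\tau''$ may change sign many times.* For compact support, see DiPerna [D], Gripenberg [G], and Chen–Li–Li [CLL]. For unbounded support, see Lin [Li] and [Sh, SS]. We combine Serre's entropies with half-plane support [Se] with the scattering theory of the entropy equation. Analyticity of $\tau$ takes the place of genuine nonlinearity.

(iii) *The coarse-grained energy production has no sign, and the energy may concentrate.* We show that the stress is close to a dissipative functional of the past stretch, using a change of variables like that of Andrews [A] and Pego [P]. We then prove approximate inequalities for the truncated entropies, which are almost insensitive to concentration.

Section 2 states the result. Section 3 contains the uniform estimates, and §4 constructs the limit. In §5 we reduce the Young measure, and in §6 we prove the entropy inequality. The Appendix collects analytic facts.

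## 2. Mathematical Problem and Main Theorem

### 2.1. The Potential and the Tension

We assume that $V$ is smooth and not quadratic, that its derivatives of order at least two are bounded, and that

$$
0<c_1\le V''\le c_2,\qquad |V''(r)-V''_\pm|\le Ce^{-\gamma|r|}\quad\text{for }\pm r>0, \tag{2.1}
$$

for some positive constants $V''_\pm$ and $\gamma$. Normalize $\int e^{-V}=1$, and put

$$
G(\lambda)=\log\int e^{\lambda r-V(r)}dr,\qquad \pi_\lambda(dr)=e^{\lambda r-V(r)-G(\lambda)}dr .
$$

Then $\pi_\lambda(V')=\lambda$, and $\pi_\lambda$ has mean $\bar r(\lambda)=G'(\lambda)$. The Cramér–Rao and Poincaré inequalities give $1/c_2\le G''\le1/c_1$. Let $W$ be the Legendre transform of $G$. The tension is $\tau=W'=\bar r^{-1}$, so $c_1\le\tau'\le c_2$.

The product measure $\pi=(\pi_0\otimes\mathcal N(0,1))^{\otimes n}$ is invariant for (1.1). For a Lipschitz function $g$ on $\mathbb R^2$, let $\hat g(r,p)$ be its mean under $\pi_{\tau(r)}\otimes\mathcal N(p,1)$. The function $\hat g$ is Lipschitz, since its derivatives are bounded covariances.

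### 2.2. Entropy Functions

A pair $(\eta,q)$ is an entropy pair of (1.2) if

$$
q_p=-\eta_r,\qquad q_r=-\tau'\eta_p. \tag{2.2}
$$

The physical pair is $(\mathcal E,-p\tau(r))$, where $\mathcal E=\frac12p^2+W(r)$. Set

$$
c=\sqrt{\tau'},\qquad Z(r)=\int_0^rc,\qquad w=p+Z,\qquad z=p-Z,\qquad \kappa=\frac12\frac{d\log c}{dZ}.
$$

By Lemma A.3, $\kappa$ is an analytic function of $Z$ that decays exponentially. For $A=c^{1/2}\eta-c^{-1/2}q$ and $B=c^{1/2}\eta+c^{-1/2}q$, system (2.2) becomes

$$
(\partial_Z-\partial_p)A=\kappa B,\qquad(\partial_Z+\partial_p)B=\kappa A. \tag{2.3}
$$

For two pairs $\mathbf e_i=(\eta_i,q_i)$, we have $\det(\mathbf e_1,\mathbf e_2)=\frac12(A_1B_2-A_2B_1)$.

For $k\in\mathbb R$, let $\mathcal P_k$ be the two-dimensional space of complex pairs with $(A,B)=e^{ikp}\psi(Z)$. The function $\psi=(\alpha,\beta)$ solves

$$
\alpha'=ik\alpha+\kappa\beta,\qquad\beta'=-ik\beta+\kappa\alpha, \tag{2.4}
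$$

so $|\psi(Z)|\le e^{\|\kappa\|_{L^1}}|\psi(0)|$. These pairs are therefore bounded. By (2.2), the first and second derivatives of $\eta$ are bounded too.

### 2.3. Entropy Solutions and the Main Theorem

We assume that $\sigma=\sigma_n$ satisfies

$$
\sigma/n\to0,\qquad n/\sigma^2\to0. \tag{2.5}
$$

The initial law is $f_0\pi$. We require that, for some $U_0\in L^2(\mathbb T;\mathbb R^2)$ and every $\varphi\in C(\mathbb T)$,

$$
H_n:=\int f_0\log f_0\,d\pi\le C_0n,\qquad
\frac1n\sum_j\varphi(j/n)(r_j,p_j)(0)\to\int\varphi\, U_0\quad\text{in probability}. \tag{2.6}
$$

Fix $T>0$ and integers $l_n\to\infty$ with $l_n/n\to0$. The block average of $g$ is

$$
g^n(t,x)=\frac1{l_n}\sum_{i=0}^{l_n-1}g\big(r_{\lfloor nx\rfloor+i}(nt),\,p_{\lfloor nx\rfloor+i}(nt)\big).
$$

Let $\bar U^n$ denote the block average of $(r,p)$.

**Definition 2.1.** A *finite-energy entropy solution* is a weakly continuous map $U=(r,p):[0,T]\to L^2(\mathbb T;\mathbb R^2)$ with $U(0)=U_0$ that satisfies (1.2) and

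$$
\partial_t\mathcal E(U)-\partial_x\big(p\,\tau(r)\big)\le0 \tag{2.7}
$$

in the sense of distributions on $(0,T)\times\mathbb T$.

**Theorem 2.1.** *Let $V$ be as in §2.1, and assume (2.5)–(2.6).*

1. *The laws of $\bar U^n$ are tight in $L^q((0,T)\times\mathbb T)$ for $1\le q<2$.*
2. *Every limit law is carried by finite-energy entropy solutions, and $\mathbb E\sup_{t\le T}\int\mathcal E(U(t))\,dx\le C_0$.*
3. *For every Lipschitz $g$, $\;g^n-\hat g(\bar U^n)\to0$ in $L^1((0,T)\times\mathbb T)$ in probability.*
4. *If $H_n/n\to\int\mathcal E(U_0)$, then almost surely $\int\mathcal E(U(t))\le\int\mathcal E(U_0)$ for all $t$, and $U(t)\to U_0$ in $L^2$ as $t\to0$.*

**Remark 2.1.** The hypothesis of part 4 holds for local Gibbs initial laws. We do not prove uniqueness in the class of Definition 2.1, so convergence is along subsequences. The case of bounded $\sigma$ is not covered.

## 3. Uniform Estimates for the Chain

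### 3.1. Viscous Units

From now on time is $s=\mathsf t/\sigma$. Put

$$
N=n/\sigma\to\infty,\qquad\vartheta=N^2/n\to0,\qquad(Dv)_j=\sigma(v_{j+1}-v_j),\qquad K=D^*D=DD^*.
$$

With rescaled standard Brownian motions, (1.1) reads

$$
dr=Dp\,ds,\qquad dp=-D^*\big(V'(r)+Dp\big)ds+\sqrt2\,D^*dB,\qquad0\le s\le NT. \tag{3.1}
$$

Scalar functions act on vectors coordinatewise, and $|\cdot|$ is the Euclidean norm. Our space-time norm is

$$
\|v\|^2=\frac1n\int_0^{NT}|v(s)|^2\,ds .
$$

For $M\in\{1,2,4,\dots\}$, define the spectral projections $Q_M=\mathbf 1_{\{K<M^2\}}$ and $P_M=1-Q_M$. Write $Q=Q_1$ and $P=P_1$. The eigenvalues of $K$ are $4\sigma^2\sin^2(\pi m/n)\ge16m^2/N^2$ for $|m|\le n/2$. Hence

$$
d_M:=\operatorname{rank}Q_M\le2MN,\quad \operatorname{tr}(K^{-1}P_M)\le CN,\quad|DQ_Mv|\le M|v|,\quad|P_Mv|\le M^{-1}|Dv| .
$$

Constants $C$ are independent of $n$ and $M$, while $C_M$ may depend on $M$.

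Let $f=f_s$ be the density at time $s$. Its entropy does not increase, so the entropy inequality gives

$$
\sup_s\mathbb E\big(|r|^2+|p|^2\big)\le Cn. \tag{3.2}
$$

In this section we may take $f_0$ to be a positive constant plus a nonnegative $C_c^\infty$ function. Indeed, a general $f_0$ is an $L^1(\pi)$-limit of such densities with entropy at most $H_n+1$, and the bounds (3.5) and (3.6) below pass to the limit by Fatou's lemma.

The density solves $\partial_sf=L^*f$, where

$$
L^*=-Dp\cdot\partial_r+V'(r)\cdot D\partial_p+\operatorname{tr}(K\partial_p^2)-Kp\cdot\partial_p .
$$

This operator generates a diffusion with additive noise whose drift has bounded derivatives. So on bounded time intervals $f$ is bounded below and has bounded derivatives in $(r,p)$. This justifies the computations that follow.

### 3.2. Dissipation in the Stretch Variables

**Lemma 3.1.** *We have*

$$
\int_0^\infty\!\!\int\frac{|D\partial_pf|^2}f\,d\pi\,ds+\int_1^\infty\!\!\int\frac{|P\partial_rf|^2}f\,d\pi\,ds\le Cn. \tag{3.3}
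$$

*Proof.* The first term is the total entropy dissipation, which is at most the initial entropy.

Let $\mathcal T=\partial_s-L^*$. Differentiating $\mathcal Tf=0$ gives

$$
\mathcal T\partial_rf=V''(r)D\partial_pf,\qquad\mathcal T\partial_pf=-D^*\partial_rf-K\partial_pf .
$$

Set $\mathbf a=P\partial_rf$, $\mathbf b=D\partial_pf$, and $\mathbf c=K^{-1}P\mathbf b$. Then $|\mathbf c|\le|\mathbf b|$, and

$$
\mathcal T\mathbf a=PV''(r)\mathbf b,\qquad\mathcal T\mathbf c=-\mathbf a-P\mathbf b .
$$

The map $(f,\mathbf v)\mapsto|\mathbf v|^2/f$ is convex, and $L^*$ is a diffusion operator preserving $\pi$. Therefore

$$
\frac d{ds}\int\frac{|\mathbf v|^2}f\,d\pi\le2\int\frac{\mathbf v\cdot\mathcal T\mathbf v}f\,d\pi .
$$

Take $\epsilon(s)=\frac14\min(s,1)$ and $\mathcal J=\epsilon\int|\epsilon\mathbf a+\mathbf c|^2f^{-1}d\pi$. We obtain

$$
\mathcal J'\le\int\Big(\epsilon'|\epsilon\mathbf a+\mathbf c|^2+2\epsilon(\epsilon\mathbf a+\mathbf c)\cdot\big((\epsilon'-1)\mathbf a+\epsilon PV''\mathbf b-P\mathbf b\big)\Big)\frac{d\pi}f .
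$$

The coefficient of $|\mathbf a|^2$ is $\epsilon^2(3\epsilon'-2)\le-\frac54\epsilon^2$. The other terms are at most $C(\epsilon|\mathbf a||\mathbf b|+|\mathbf b|^2)$. Thus

$$
\mathcal J'\le\int\big(-\epsilon^2|\mathbf a|^2+C|\mathbf b|^2\big)\frac{d\pi}f .
$$

Since $\mathcal J(0)=0$ and $\mathcal J\ge0$, integration proves (3.3). ∎

### 3.3. Local Equilibrium

Given $\omega=(r,p)$, define $\lambda,\mu\in\operatorname{Ran}Q$ by

$$
Q\bar r(\lambda)=Qr,\qquad\mu=Qp. \tag{3.4}
$$

Thus $\lambda$ is the unique maximizer of $\lambda\cdot r-\sum_jG(\lambda_j)$ on $\operatorname{Ran}Q$. Uniform convexity gives $|\lambda|\le C(|r|+\sqrt n)$. Let $\pi_{\lambda,\mu}=\bigotimes_j\pi_{\lambda_j}\otimes\mathcal N(\mu_j,1)$.

**Lemma 3.2.** *Let $\Psi$ be a $1$-Lipschitz map from $\mathbb R^{2n}$ to a Euclidean space. Suppose that its derivative has squared Hilbert–Schmidt norm at most $m$. Then*

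$$
\mathbb E\|\Psi(\omega)-\pi_{\lambda,\mu}(\Psi)\|^2\le C(1+Nm/n). \tag{3.5}
$$

*Proof.* The argument has three steps.

**1.** Let $\gamma_{\bar\omega}$ be $\pi$ conditioned on $(Qr,Qp)=\bar\omega$, and put $\bar\Psi(\bar\omega)=\gamma_{\bar\omega}(\Psi)$. This measure is uniformly log-concave on an affine space, so Lemma A.1 applies. The Poincaré inequality gives $\gamma_{\bar\omega}|\Psi-\bar\Psi|^2\le Cm$. Coupling the conditional law of $f\pi$ optimally with $\gamma_{\bar\omega}$ then gives

$$
\int|\Psi-\bar\Psi|^2f\,d\pi\le Cm+C\int\frac{|P\partial_rf|^2+|P\partial_pf|^2}f\,d\pi .
$$

**2.** Let $\mathcal H=\sum_j(\frac12p_j^2+V(r_j))$. For a unit vector $e\in(\operatorname{Ran}Q)^2$,

$$
\partial_e\bar\Psi=\gamma_{\bar\omega}(\partial_e\Psi)-\operatorname{Cov}_{\gamma_{\bar\omega}}(\Psi,\partial_e\mathcal H).
$$

The Hessian of $\mathcal H$ is bounded. Applying the Poincaré inequality to each scalar projection of $\Psi$, we see that $\bar\Psi$ is $C$-Lipschitz.

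Fix $\bar\omega$ and the corresponding $(\lambda,\mu)$. Since $\lambda,\mu\in\operatorname{Ran}Q$, the measure $\pi_{\lambda,\mu}$ has the same conditional laws as $\pi$. Under this measure $(Qr,Qp)$ has mean $\bar\omega$ and total variance at most $Cd_1$. Hence

$$
|\pi_{\lambda,\mu}(\Psi)-\bar\Psi(\bar\omega)|^2\le Cd_1 .
$$

**3.** Integrate these bounds over $1\le s\le NT$. Use (3.3), the inequality $|P\partial_pf|\le|D\partial_pf|$, and $Nd_1/n\le2\vartheta$. On $0\le s\le1$, use (3.2) and $|\Psi-\pi_{\lambda,\mu}(\Psi)|\le C(|\omega|+\sqrt n)$. ∎

### 3.4. Gradient Estimates

Define $g_M=-DK^{-1}P_Mp$ and

$$
\Lambda^n_M=\|DQ_Mp\|^2+\|Q_MPr\|^2+\|Q_MPV'(r)\|^2+\|DQr\|^2+\|QV'(r)-\tau(Qr)\|^2 .
$$

The quantity $\Lambda^n_M$ is nondecreasing in $M$.

**Proposition 3.1.** *We have*

$$
\mathbb E\Lambda_M^n\le C+C_M\vartheta,\qquad\mathbb E\|g_M\|^2\le CM^{-4}+C\vartheta,\qquad\mathbb E\|\bar r(\lambda)-Qr\|^2\le C. \tag{3.6}
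$$

*Proof.* **1.** For a symmetric matrix $\Gamma$, Gaussian integration by parts gives

$$
\int p\cdot\Gamma p\,f\,d\pi=\int\Gamma p\cdot\partial_pf\,d\pi+\operatorname{tr}\Gamma .
$$

For $\Gamma=KQ_M$, the integrand on the right is at most $|DQ_Mp||D\partial_pf|$. For $\Gamma=K^{-1}P_M$, it is at most $M^{-2}|g_M||D\partial_pf|$. Young's inequality and (3.3) give the bounds on $DQ_Mp$ and $g_M$.

**2.** Lemma 3.2, applied to $c_2^{-1}Q_MV'(r)$ and to $Q_Mr$, gives

$$
\mathbb E\|Q_MV'(r)-\lambda\|^2+\mathbb E\|Q_M(r-\bar r(\lambda))\|^2\le C+C_M\vartheta. \tag{3.7}
$$

**3.** Put $y=Qr$. By (3.1), up to the differential of a martingale,

$$
\tfrac12\,d\big(|\mu+D^*y|^2-|\mu|^2\big)=\big(|D\mu|^2-Dy\cdot DQV'(r)\big)ds .
$$

By (3.4),

$$
Dy\cdot D\lambda=D\bar r(\lambda)\cdot D\lambda\ge c_1|D\bar r(\lambda)|^2,\qquad|Dy|\le|D\bar r(\lambda)|.
$$

Also $|D(QV'(r)-\lambda)|\le|QV'(r)-\lambda|$. Taking expectations and using (3.2), (3.7), and Step 1, we get $\mathbb E\|D\bar r(\lambda)\|^2\le C$.

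Finally, $|\bar r(\lambda)-y|=|P\bar r(\lambda)|\le|D\bar r(\lambda)|$ and $|\lambda-\tau(y)|\le c_2|\bar r(\lambda)-y|$. Together with (3.7) and $P\lambda=0$, these give the remaining bounds. ∎

## 4. Tightness of the Coarse-Grained Fields

Fix $M$ and take $n$ large. We identify $v\in\operatorname{Ran}Q_M$ with its trigonometric interpolant in the variable $\xi=j/\sigma\in\mathbb R/N\mathbb Z$. Its frequencies are at most $2M$, and

$$
\|v\|^2=\frac1N\iint v^2\,d\xi\,ds,\qquad\|Dv\|\le\|v_\xi\|\le2\|Dv\| .
$$

We use this integral norm for general functions of $(s,\xi)$ too. It differs from the lattice norm by at most $\sigma^{-1}\|v_\xi\|$. If $\mathcal A$ denotes averaging over $[\xi,\xi+1/\sigma]$, then $D=\partial_\xi\mathcal A$ and $-D^*=\partial_\xi\mathcal A^*$.

To remove the noise, let $\zeta=\zeta_M$ solve

$$
d\zeta=-\zeta\,ds+\sqrt2\,Q_MdB,\qquad\zeta(0)=0 .
$$

Then $\mathbb E|\zeta|^2\le d_M$, so $\mathbb E\|\zeta\|^2\le C_M\vartheta$. Define

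$$
Y=(y,u)=(Q_Mr,\;Q_Mp-D^*\zeta).
$$

This field is $C^1$ in $s$. By (3.1), it satisfies

$$
y_s=u_\xi+\partial_\xi e_1,\qquad u_s=\partial_\xi\big(\tau(y)+u_\xi+R\big),\qquad R=Q_MV'(r)-\tau(y)+e_2, \tag{4.1}
$$

where

$$
e_1=(\mathcal A-1)u+\mathcal AD^*\zeta,\qquad e_2=(\mathcal A^*-1)Q_MV'(r)+(\mathcal A^*\mathcal A-1)u_\xi+\mathcal A^*(K-1)\zeta .
$$

In macroscopic variables, write $U^n_M(t,x)=Y(Nt,Nx)$ and $U^n=U_1^n$. The squared $L^2(dt\,dx)$-norm is $N^{-1}\|\cdot\|^2$. Let $X_n=n^{-1}\log^+f_0(\omega(0))$, so that $\mathbb EX_n\le(H_n+1)/n$.

**Proposition 4.1.** *Every subsequence has a further subsequence along which the chains and their Brownian motions can be realized on one probability space so that, almost surely:*

1. *$U^n\to U$ in $C([0,T];H^{-2})$ with $U(0)=U_0$, the sequence $U^n$ generates a Young measure $\nu_{t,x}$, and $X_n\to X$.*
2. *The quantity $N^{-1}\|\omega\|^2$ is bounded in $n$, and so is $n^{-1}|\omega(Nt)|^2$ for each rational $t$.*
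3. *For each $M$, $\|\zeta_M\|\to0$. Moreover,*
$$
\Lambda:=\sup_M\lim_n\Lambda^n_M<\infty,\qquad\lim_n\|g_M\|=o(M^{-1})\quad\text{as }M\to\infty .
$$

*Proof.* By (3.2), (3.6), and (4.1), the sequences $U^n(0)$, $U^n$, and $\partial_tU^n$ are bounded in mean square in $L^2_x$, $L^2_{t,x}$, and $L^2_tH^{-1}_x$, respectively. So $U^n$ is tight in $C([0,T];H^{-2})$, and its Young measures are tight. The countably many real random variables in the statement are tight as well.

Apply the extended Skorokhod theorem, which realizes the underlying random elements together with almost surely convergent functionals of them [Ka, Corollary 6.12]. Part 3 follows from (3.6) and Fatou's lemma. Here we use monotonicity in $M$ for $\Lambda$, and $\mathbb E\sum_MM^2\lim_n\|g_M\|^2<\infty$ for $g_M$.

For a fixed trigonometric polynomial $\varphi$ and large $n$,

$$
\int\varphi\,U^n(t)\,dx=\frac1n\sum_j\varphi(j/n)\,(r,\,p-D^*\zeta)_j(Nt). \tag{4.2}
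$$

With (2.6), this gives $U(0)=U_0$. ∎

On the lattice, $\|Dy\|^2\le CM^2\Lambda^n_M$ and $\|Q_MV'(r)-\tau(y)\|^2\le C\Lambda^n_M$. Also

$$
\|DQ_MV'(r)\|\le M\|Q_MV'(r)-\tau(y)\|+c_2\|Dy\| .
$$

By Bernstein's inequality and (4.1), almost surely, for each fixed $M$,

$$
\sup_n\big(\|Y_s\|+\|Y_\xi\|+\|Y_{\xi\xi}\|+\|y_{s\xi}\|+\|R\|+\|R_\xi\|\big)<\infty, \tag{4.3}
$$

and $e_1,e_2$ tend to zero in $\|\cdot\|$ together with all their $\xi$-derivatives. Moreover, $\limsup_n\|u_\xi\|^2\le C\Lambda$ for every $M$, and $U^n_M-U^n\to0$ in $L^2(dt\,dx)$.

## 5. Stochastic Compensated Compactness Framework

The main result of this section is the following.

**Theorem 5.1.** *Let $\nu$ be a probability measure on $\mathbb R^2$ with finite second moments. Suppose that*

$$
\langle\nu,\det(\mathbf e_1,\mathbf e_2)\rangle=\det\big(\langle\nu,\mathbf e_1\rangle,\langle\nu,\mathbf e_2\rangle\big)\qquad\text{for all }\mathbf e_1,\mathbf e_2\in\textstyle\bigcup_k\mathcal P_k. \tag{5.1}
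$$

*Then $\nu$ is a Dirac mass.*

### 5.1. Scattering for the Entropy Equation

System (2.4) is the Zakharov–Shabat system, and we use its Jost solutions. Let $\psi_k^\pm=(\alpha^\pm_k,\beta^\pm_k)$ be the solutions with $e^{-ikZ}\psi_k^\pm\to(1,0)$ as $Z\to\pm\infty$. The functions $\mathsf a=e^{-ikZ}\alpha$ and $\mathsf b=e^{ikZ}\beta$ satisfy

$$
\mathsf a'=\kappa e^{-2ikZ}\mathsf b,\qquad\mathsf b'=\kappa e^{2ikZ}\mathsf a. \tag{5.2}
$$

Iterating (5.2) from $\pm\infty$ gives

$$
e^{-ikZ}\psi^\pm_k(Z)=\int_{[0,\infty)}e^{\pm ik\rho}\,\mathcal K^\pm(Z,d\rho), \tag{5.3}
$$

where $\mathcal K^\pm$ are $\mathbb R^2$-valued measures of total variation at most $e^{\|\kappa\|_{L^1}}$. Indeed, in each term of the series the integration variables are ordered, and $\rho$ is twice a sum of gaps between them.

The function $\tilde\psi_k^\pm=(\beta^\pm_{-k},\alpha^\pm_{-k})$ also solves (2.4). Define $a$ and $b$ by

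$$
\psi_k^+=a(k)\psi_k^-+b(k)\tilde\psi_k^-. \tag{5.4}
$$

Thus $(a,b)$ is the limit at $-\infty$ of the functions $(\mathsf a,\mathsf b)$ associated with $\psi_k^+$. Determinants of solutions are constant in $Z$, so

$$
\det(\psi_k^+,\tilde\psi_k^-)=a(k),\qquad\det(\psi_k^-,\tilde\psi_k^+)=a(-k). \tag{5.5}
$$

**Lemma 5.1.** *The functions $a$ and $1/a$ are bounded and continuous on $\{\operatorname{Im}k\ge0\}$, and holomorphic in its interior. On $\mathbb R$, the function $b$ has only isolated zeros, and $|b(k)|\le Ce^{-\delta|k|}$ for some $\delta>0$.*

*Proof.* **1.** The series behind (5.3) gives the assertions for $a$. For $\operatorname{Im}k\ge0$, the solution $\psi^+_k$ satisfies

$$
(|\alpha|^2-|\beta|^2)'=-2\operatorname{Im}k\,(|\alpha|^2+|\beta|^2)\le0 .
$$

Since $|\beta|<|\alpha|$ near $+\infty$, this inequality holds for all $Z$. Hence $|\mathsf a'|\le|\kappa||\mathsf a|$, and $|a|\ge e^{-\|\kappa\|_{L^1}}$.

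**2.** Let $\delta$ be as in Lemma A.3, and let $k$ be real. The solution of (5.2) extends holomorphically to $|\operatorname{Im}Z|<\delta$, with the same limits along every horizontal line. On the line $\operatorname{Im}Z=h$, the pair $(\mathsf a,e^{2kh}\mathsf b)$ solves a system whose coefficients have modulus $|\kappa|$. Thus $e^{2kh}|b(k)|\le C$. Taking $h=\pm\delta/2$ gives the decay.

**3.** Since $\kappa$ decays exponentially, $b$ is holomorphic near $\mathbb R$. Suppose that $b\equiv0$. On $\mathbb R$ we have $|a|^2-|b|^2=1$, so $|a|=1$ there. The maximum principle for $a$ and $1/a$ makes $a$ constant. However, the series gives

$$
a(ih)=1+\iint_{Z_1<Z_2}\kappa(Z_1)\kappa(Z_2)e^{-2h(Z_2-Z_1)}+O(h^{-2})=1+\frac{\|\kappa\|_{L^2}^2}{2h}+o(h^{-1})
$$

as $h\to\infty$. This contradicts $\kappa\not\equiv0$. ∎

### 5.2. Proof of Theorem 5.1

For $g\in C_c^\infty(\mathbb R)$, write $g(x)=\int e^{ikx}\check g(k)\,dk$. We say that a bounded function $m$ has *spectrum* in a closed set $S$ if $\int m\check g\,dk=0$ whenever $\operatorname{supp}g\cap S=\emptyset$. By Lemma 5.1 and the Paley–Wiener theorem, if $m$ is the Fourier transform of a finite measure on $[x_0,\infty)$, then $m/a$ has spectrum in $[x_0,\infty)$.

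**1.** Let $\mathbf e_k^\pm,\tilde{\mathbf e}^\pm_k\in\mathcal P_k$ be the pairs given by $\psi_k^\pm,\tilde\psi_k^\pm$, and let $F^\pm(k),\tilde F^\pm(k)$ be their $\nu$-means. By (5.3),

$$
F^\pm(k)=\int e^{ikx}\,\mathfrak m^\pm(dx)
$$

for finite $\mathbb R^2$-valued measures $\mathfrak m^\pm$. The pair $\mathbf e^\pm[g]=\int\check g(k)\mathbf e_k^\pm\,dk$ has mean $\mathfrak m^\pm(g)$, and (5.1) extends to such pairs by Fubini's theorem.

By (5.3), the value of $\mathbf e^\pm[g]$ at $(r,p)$ involves only $g(w\pm\rho)$ with $\rho\ge0$. So if $\operatorname{supp}g_1\subset(x,\infty)$ and $\operatorname{supp}g_2\subset(-\infty,x)$, the pairs $\mathbf e^-[g_1]$ and $\mathbf e^+[g_2]$ have disjoint supports. Define subspaces of $\mathbb R^2$ by

$$
\mathsf E(x)=\{\mathfrak m^-(g):\operatorname{supp}g\subset(x,\infty)\},\qquad\mathsf W(x)=\{\mathfrak m^+(g):\operatorname{supp}g\subset(-\infty,x)\}.
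$$

Then (5.1) gives

$$
\det\big(\mathsf E(x),\mathsf W(x)\big)=0. \tag{5.6}
$$

Both subspaces are monotone in $x$, so they are locally constant outside a finite set. Call the points outside this set regular.

**2.** We claim that $\mathsf E(x)+\mathsf W(x)=\mathbb R^2$ at every regular point. Otherwise there are $x_1<x_2$ and a linear form $\ell\ne0$ such that $\ell F^-$ has spectrum in $(-\infty,x_1]$ and $\ell F^+$ has spectrum in $[x_2,\infty)$. By (5.4),

$$
\frac ba\,\ell\tilde F^-=\frac{\ell F^+}a-\ell F^- .
$$

The right side has no spectrum in $(x_1,x_2)$. The left side decays exponentially, so its Fourier transform is real-analytic. Hence both sides vanish.

The zeros of $b$ are isolated, so $\ell\tilde F^-\equiv0$. Also $\ell F^-=\ell F^+/a$ has empty spectrum, so $\ell F^-\equiv0$. But $\mathbf e_0^-$ and $\tilde{\mathbf e}_0^-$ are linearly independent, and they are constant by (2.2). This forces $\ell=0$, a contradiction.

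**3.** By the claim and (5.6), one of $\mathsf E(x)$ and $\mathsf W(x)$ is zero at every regular point. With $x_*=\sup\{x:\mathsf W(x)=0\}$, we obtain

$$
\operatorname{supp}\mathfrak m^+\subset[x_*,\infty),\qquad\operatorname{supp}\mathfrak m^-\subset(-\infty,x_*].
$$

The number $x_*$ is finite, because $F^\pm(0)\neq0$.

The reflection $(\eta,q)(r,p)\mapsto(\eta,-q)(r,-p)$ maps $\mathbf e^\pm_{-k}$ to $\tilde{\mathbf e}_k^\pm$, and the image of $\nu$ under $p\mapsto-p$ again satisfies (5.1). Applying the above to that measure, we find $\tilde x_*$ such that $\tilde F^-$ has spectrum in $[\tilde x_*,\infty)$ and $\tilde F^+$ has spectrum in $(-\infty,\tilde x_*]$. By (5.1) and (5.5),

$$
\tfrac12a(k)\langle\nu,e^{2ikp}\rangle=\det(F^+,\tilde F^-),\qquad\tfrac12a(-k)\langle\nu,e^{2ikp}\rangle=\det(F^-,\tilde F^+).
$$

The first identity shows that $2p\ge x_*+\tilde x_*$ holds $\nu$-almost surely. The second gives the reverse inequality. Thus $p$ is $\nu$-almost surely constant.

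**4.** For $k\ne0$, the elements of $\mathcal P_k$ are $e^{ikp}(\phi,-\phi'/(ik))$, where $\phi''+k^2\tau'\phi=0$. By §2.2,

$$
|k\phi|+|\phi'|\le C\big(|k\phi(0)|+|\phi'(0)|\big).
$$

Choose $(\phi,\phi')(0)=(0,1)$ and $(1/(ik),0)$. The two resulting pairs have gradients bounded uniformly in $k$. After subtracting constants, which does not affect (5.1), they converge as $k\to0$ to $(r,-p)$ and $(p,-\tau(r))$. Dominated convergence gives

$$
\operatorname{Cov}_\nu(r,\tau(r))=\operatorname{Var}_\nu(p)=0 .
$$

Since $\tau'\ge c_1$, the variable $r$ is constant too. ∎

### 5.3. Strong Convergence

**Proposition 5.1.** *In the setting of Proposition 4.1, almost surely, $U^n_M\to U$ in $L^q((0,T)\times\mathbb T)$ for all $M$ and $q<2$, and $U$ solves (1.2).*

*Proof.* Take $M=1$, and regard $\mathcal R^n=(e_1,u_\xi+R)$ as a function of $(t,x)$. By (4.3),

$$
\|\partial_xU^n\|_{L^2}=O(N^{1/2}),\qquad\|\mathcal R^n\|_{L^2}=O(N^{-1/2}).
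$$

For $(\eta,q)\in\mathcal P_k$, equation (4.1) gives

$$
\partial_t\eta(U^n)+\partial_xq(U^n)=\partial_x\big(\nabla\eta(U^n)\cdot\mathcal R^n\big)-\nabla^2\eta(U^n)\,\partial_xU^n\cdot\mathcal R^n .
$$

The first term on the right tends to zero in $H^{-1}$, and the second is bounded in $L^1$. Lemma A.2 yields (5.1) for $\nu_{t,x}$ at almost every $(t,x)$. This holds first for rational frequencies, and then for all frequencies by continuity.

Since $U^n$ is bounded in $L^2$, almost every $\nu_{t,x}$ has finite second moments. By Theorem 5.1 it is a Dirac mass. So $U^n\to U$ in measure, and hence in $L^q$ for $q<2$. As $\tau$ is Lipschitz, we can pass to the limit in (4.1). ∎

## 6. The Entropy Inequality: Proof of Theorem 2.1

### 6.1. A Stress Functional with Memory

Let $\mathsf y:[s_0,s_1]\to\mathbb R$ be a deterministic $C^1$ path, and let $\beta$ be a Brownian motion. Consider the McKean–Vlasov equation

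$$
d\chi=-\big(V'(\mathsf y+\chi)-v\big)ds+\sqrt2\,d\beta,\qquad v(s)=\mathbf E\,V'(\mathsf y+\chi),\qquad\chi(s_0)\sim\mathcal N(0,1). \tag{6.1}
$$

Its coefficients are Lipschitz, so it has a unique solution. Write $v=\mathcal V[\mathsf y]$. We have $\mathbf E\chi=0$ and $(\mathbf E\chi^2)'\le-2c_1\mathbf E\chi^2+2$, so $\mathbf E\chi^2\le C$. Because the noise is additive, $\chi$ is defined pathwise for all $\mathsf y$ at once.

**Lemma 6.1.** *The following hold with constants independent of $s_0$ and $s_1$.*

1. *Let $\Delta$ denote differences between two solutions with the same $\beta$ and $\chi(s_0)$. Then*
$$
\Delta\mathsf y\,\Delta v\ge c_1(\Delta\mathsf y)^2+\tfrac12\big(\mathbf E(\Delta\chi)^2\big)' . \tag{6.2}
$$
*For every realization, $\int\big((\Delta\chi)^2+(\Delta v)^2\big)ds\le C\int(\Delta\mathsf y)^2ds$.*

2. *There is an absolutely continuous function $\mathfrak h\ge0$ such that $R^\flat=v-\tau(\mathsf y)$ satisfies*
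$$
\mathfrak h'\le\mathsf y'R^\flat,\qquad|R^\flat|\le C\min\Big(1,\frac{\sqrt{\mathfrak h}}{1+|\mathsf y|}\Big),\qquad\int\mathfrak h\,ds\le C+C\int(\mathsf y')^2ds. \tag{6.3}
$$

*Proof.* **1.** We have $(\Delta\chi)'=-m(\Delta\mathsf y+\Delta\chi)+\Delta v$ with a random coefficient $m\in[c_1,c_2]$, and $\Delta v=\mathbf E[m(\Delta\mathsf y+\Delta\chi)]$. Since $\mathbf E\Delta\chi=0$,

$$
\tfrac12\big(\mathbf E(\Delta\chi)^2\big)'=-\mathbf E\big[m\,\Delta\chi(\Delta\mathsf y+\Delta\chi)\big]=\Delta\mathsf y\,\Delta v-\mathbf E\big[m(\Delta\mathsf y+\Delta\chi)^2\big].
$$

The last expression gives (6.2). The middle one bounds $\int\mathbf E(\Delta\chi)^2$, and therefore $\int(\Delta v)^2$, by $C\int(\Delta\mathsf y)^2$. The equation for $\Delta\chi$ then gives the pathwise bound.

**2.** Let $\varrho_s$ be the density of $\mathsf y+\chi$. Its mean is $\mathsf y$. With $H$ denoting relative entropy, put

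$$
\mathfrak h=H(\varrho\,|\,\pi_{\tau(\mathsf y)})=H(\varrho\,|\,\pi_0)-W(\mathsf y).
$$

The density solves $\partial_s\varrho=\partial_r\big(\varrho\,\partial_r\log(\varrho/\pi_v)\big)-\mathsf y'\partial_r\varrho$. Since $\int\varrho\,\partial_r\log(\varrho/\pi_v)=0$, the entropy identity for this equation is

$$
\mathfrak h'=\mathsf y'R^\flat-\int\varrho\,\big|\partial_r\log(\varrho/\pi_v)\big|^2 .
$$

By Lemma A.1, the last integral is at least $2c_1H(\varrho\,|\,\pi_v)\ge2c_1\mathfrak h$.

Both $\varrho$ and $\pi_{\tau(\mathsf y)}$ have mean $\mathsf y$ and bounded variance. So $v$ and $\tau(\mathsf y)$ are within $C$ of $V'(\mathsf y)$. This gives $|R^\flat|\le C$ and, with (2.1), $\mathfrak h(s_0)\le C$.

Let $(\rho_0,\rho_1)$ be an optimal coupling of the two laws, and let $\rho_\theta=(1-\theta)\rho_0+\theta\rho_1$. Choose the sign $\pm$ to be that of $\mathsf y$. Since the means agree,

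$$
|R^\flat|=\Big|\mathbf E\Big[(\rho_1-\rho_0)\int_0^1\big(V''(\rho_\theta)-V''_\pm\big)d\theta\Big]\Big| .
$$

The inner integral is bounded. It is $O(e^{-\gamma|\mathsf y|/2})$ outside an event of probability $C/\mathsf y^2$. The Cauchy–Schwarz inequality and Lemma A.1 give the second bound in (6.3). Finally, $\mathfrak h'+2c_1\mathfrak h\le C|\mathsf y'|\sqrt{\mathfrak h}$ gives the third. ∎

### 6.2. Identification of the Stress

A *window* is an interval $I=[t_0,t_1]\subset[0,T]$ with rational endpoints. The norm $\|\cdot\|_I$ is the restriction of $\|\cdot\|$ to $s/N\in I$. Given $M$ and $I$, put $s_0=Nt_0$ and

$$
v(\cdot,\xi)=\mathcal V[y(\cdot,\xi)],\qquad R^\flat=v-\tau(y).
$$

Here the deterministic functional $\mathcal V$ is evaluated on the random path $y=Q_Mr$.

**Lemma 6.2.** *Along a further subsequence, almost surely, for all $M$ and all windows $J\subset\operatorname{int}I$,*

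$$
\limsup_n\|R-R^\flat\|_J\le C\lim_n\|g_M\|+CM^{-1}\limsup_n\|Dy\|_I. \tag{6.4}
$$

*Proof.* **1.** Let $\mathsf y$ be a deterministic path in $\operatorname{Ran}Q_M$. At each site $j$, solve (6.1) with the path $\mathsf y_j$ and the Brownian motion $B_j$ of the chain. The initial values $\chi_j(s_0)$ are independent auxiliary Gaussian variables. Put

$$
\Phi(\mathsf y)=\|Q_M\chi\|_I+\big\|Q_M\big(V'(\mathsf y+\chi)-\mathcal V[\mathsf y]\big)\big\|_I .
$$

Both projected vectors have independent centred coordinates of bounded variance, so $\mathbb E\Phi(\mathsf y)^2\le C_M\vartheta$.

A Cameron–Martin shift $(h_0,h)$ of $(\chi(s_0),B)$ changes $\chi$ by a solution of $\Delta'=-m\Delta+\sqrt2\,h'$, with $m\ge c_1$ and $\Delta(s_0)=h_0$. So $\Phi(\mathsf y)$ is $Cn^{-1/2}$-Lipschitz for the Cameron–Martin norm. Gaussian concentration (Lemma A.1) gives, for $\delta>0$ and large $n$, uniformly in $\mathsf y$,

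$$
\mathbb P\big(\Phi(\mathsf y)>\delta\big)\le e^{-\delta^2n/C}. \tag{6.5}
$$

**2.** Fix $\Gamma$. Let $\mathcal Y$ be the set of such paths with $|\mathsf y(s_0)|^2\le\Gamma n$ and $\|\mathsf y_s\|_I^2\le\Gamma$. Sample a path at time steps $h=\delta\Gamma^{-1/2}$. Round its $d_M$ coordinates in an orthonormal basis to multiples of $\varpi=\delta(n/(NTd_M))^{1/2}$. The resulting step function is within $2\delta$ of the path in $\|\cdot\|_I$.

The step function is determined by its initial value and by $\mathsf D=O(N^2)$ integer increments. The absolute values of these increments have sum at most

$$
\mathsf D+\varpi^{-1}(\mathsf Dh\Gamma n)^{1/2}=O(N^2).
$$

So there are at most $n^{O(N)}e^{O(N^2)}=e^{o(n)}$ such step functions. Thus $\mathcal Y$ has a $4\delta$-net of size $e^{o(n)}$.

By Lemma 6.1, $\Phi$ is $C$-Lipschitz in $\mathsf y$ for every realization. A union bound with (6.5) shows that $\sup_{\mathcal Y}\Phi\to0$ in probability. Since $y_s=DQ_Mp$, the path $y$ belongs to $\mathcal Y$ with probability at least $1-C/\Gamma$ for large $n$. Hence $\Phi(y)\to0$ in probability. Along a subsequence, this holds almost surely for all $M$ and $I$, and $n^{-1}|\chi(s_0)|^2$ is bounded.

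**3.** Take $\mathsf y=y$ and put $\Delta=P_Mr-g_M-P_M\chi$. By (3.1),

$$
d(P_Mr-g_M)=-P_MV'(r)\,ds+\sqrt2\,P_MdB .
$$

Therefore

$$
\Delta_s=-P_M\big(V'(r)-V'(y+\chi)\big)-P_Mv,\qquad r-y-\chi=\Delta+g_M-Q_M\chi .
$$

As $P_M\Delta=\Delta$, convexity of $V$ gives

$$
(|\Delta|^2)_s\le-c_1|\Delta|^2+C\big(|g_M|^2+|Q_M\chi|^2+|P_Mv|^2\big).
$$

We have $|\Delta(s_0)|^2=O(n)$, and the window $J$ starts a time of order $N$ after $s_0$. Hence

$$
\|\Delta\|_J\le C\big(\|g_M\|+\|P_Mv\|_I\big)+o(1).
$$

By Lemma 6.1, $\|P_Mv\|_I\le M^{-1}\|Dv\|_I\le CM^{-1}\|Dy\|_I$. Now use the lattice identity

$$
Q_MV'(r)-v=Q_M\big(V'(r)-V'(y+\chi)\big)+Q_M\big(V'(y+\chi)-v\big)-P_Mv .
$$

It bounds the lattice norm of $Q_MV'(r)-v$ as in (6.4). The integral norm differs by $o(1)$, because of (4.3) and $\|v_\xi\|_I\le C\|y_\xi\|_I$. Since $R-R^\flat=Q_MV'(r)-v+e_2$, the lemma follows. ∎

Until the end of §6.3, we fix a sample point at which all the preceding conclusions hold. Inequality (2.7) concerns only $U$, so we may take further subsequences depending on this point. We choose them so that the countably many bounded quantities below converge.

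**Proposition 6.1.** *Let $J\subset\operatorname{int}I$ and $I\subset(0,T)$ be windows. Then*

$$
\lim_{M\to\infty}\ \limsup_n\ \|R-R^\flat\|_J\big(\|Y_\xi\|_J+\|y_{\xi\xi}\|_J\big)=0. \tag{6.6}
$$

*Proof.* **1.** For any sequence of fields $g$ and any window,

$$
\sup_M\lim_n\|Q_Mg\|<\infty\quad\Longrightarrow\quad\lim_n\|DQ_Mg\|=o(M). \tag{6.7}
$$

Indeed, $\|DQ_Mg\|\le M'\|Q_{M'}g\|+M\|(Q_M-Q_{M'})g\|$ for $M'<M$, and $\lim_n\|Q_Mg\|^2$ is increasing and bounded in $M$.

Taking $g=Pr$ shows that $\lim_n\|Dy\|=o(M)$. By (6.4), $\limsup_n\|R-R^\flat\|_J\to0$ as $M\to\infty$, for any choice of nested windows.

**2.** We next bound $\|y_\xi\|_I$ independently of $M$. In this step, define $v$ on a larger window $I'$. Choose a smooth cutoff $0\le\phi(t)\le1$, equal to one on $I$ and supported in a window $J'\subset\operatorname{int}I'$.

Let a bar denote the average over $[\xi,\xi+h]$, so that $\bar y_\xi$ is a difference quotient. Up to terms containing $e_1$, equation (4.1) gives

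$$
\frac d{ds}\int\big(\tfrac12\bar y_\xi^2-\bar u\,\bar y_\xi\big)d\xi=\int\Big(\bar u_\xi^2-\bar y_\xi\bar v_\xi-\bar y_\xi\,\partial_\xi\overline{(R-R^\flat)}\Big)d\xi .
$$

Apply (6.2) to $\bar y_\xi\bar v_\xi$, multiply by $N^{-1}\phi(s/N)$, and integrate in $s$. The terms containing $\phi'$ vanish as $n\to\infty$, by (4.3), Lemma 6.1, and $\|u\|=O(\sqrt N)$. Young's inequality then gives

$$
\limsup_n\|\bar y_\xi\|_I^2\le C\Lambda+Ch^{-2}\limsup_n\|R-R^\flat\|_{J'}^2 .
$$

Given $M_0$, take $h=1/(2M_0)$. For $M\ge M_0$, Parseval's identity gives $\|DQ_{M_0}r\|_I\le C\|\bar y_\xi\|_I$. Letting $M\to\infty$ and using Step 1, we obtain

$$
\sup_{M_0}\lim_n\|DQ_{M_0}r\|_I^2\le C\Lambda. \tag{6.8}
$$

**3.** By (6.4) and (6.8), the first factor in (6.6) is $O(M^{-1})$. The norm $\|Y_\xi\|_J$ is bounded uniformly in $M$ in the limit $n\to\infty$. By (6.7) with $g=Dr$, the norm $\|y_{\xi\xi}\|_J$ is $o(M)$. ∎

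### 6.3. Truncated Entropies and the Local Inequality

Let $0\le\theta\le1$ be smooth, equal to one on $[-1,1]$ and supported in $[-2,2]$. For $L\in\{1,2,4,\dots\}$, put $\theta_L=\theta(\cdot/L)$.

**Lemma 6.3.** *There are smooth entropy pairs $(\eta_L,q_L)$, with $\nabla^2\eta_L$ bounded uniformly in $L$, that converge locally uniformly to $(\mathcal E,-p\tau)$ and satisfy, uniformly on $\mathbb R^2$,*

$$
\nabla\partial_p\eta_L=\tfrac12\big(\theta_L(w)\nabla w+\theta_L(z)\nabla z\big)+O(L^{-1}), \tag{6.9}
$$

$$
|\nabla\eta_L|+|\nabla q_L|\le C\big(L+L^{-1}|(r,p)|\big). \tag{6.10}
$$

*Proof.* Solve (2.3) with $A=B=c(0)^{1/2}\theta_L(p)$ at $Z=0$. The functions $c^{1/2}\theta_L(w)$ and $c^{1/2}\theta_L(z)$ have the same data. They solve (2.3) with errors

$$
\pm\kappa c^{1/2}\big(\theta_L(w)-\theta_L(z)\big)=O\big(|Z\kappa|/L\big).
$$

Integrating along characteristics and using Grönwall's inequality, we see that they differ from $A$ and $B$ by $O(L^{-1})$.

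Let $(h_1,-h_2)$ be the entropy pair corresponding to $(A,B)$. By (2.2), there is a function $\eta_L$ with

$$
\partial_p^2\eta_L=h_1,\qquad\partial_r\partial_p\eta_L=h_2,\qquad\partial_r^2\eta_L=\tau'h_1 .
$$

Choose it to agree with $\mathcal E$ to first order at the origin. Define $q_L$ by (2.2) and $q_L(0,0)=0$. This gives (6.9) and the convergence.

For (6.10), integrate the Hessian from $(0,0)$ to $(r,0)$ and then to $(r,p)$. On each segment, $\theta_L(w)$ and $\theta_L(z)$ vanish outside a set of length $CL$. ∎

**Proposition 6.2.** *The limit $U$ satisfies (2.7).*

*Proof.* The argument has five steps.

**1. Setting.** Fix $0\le\varphi\in C_c^\infty((0,T)\times\mathbb T)$ and $\delta>0$. Choose windows as in Proposition 6.1 with $\operatorname{supp}\varphi\subset J\times\mathbb T$. Then fix $M$ so that the upper limit in (6.6) is at most $\delta$. Write

$$
[g]=\frac1N\iint\varphi(s/N,\xi/N)\,g\,d\xi\,ds .
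$$

Suppose that $|F|\le C(1+|Y|+g)g$ for some $g\ge0$ with $\|g\|_I$ bounded in $n$. Then $[\partial_sF]$ and $[\partial_\xi F]$ are $O(N^{-1/2})$. This justifies each integration by parts below.

Call a quantity *negligible* if $\lim_{L\to\infty}\limsup_n|\cdot|=0$. Evaluate $w,z,Z$ at $Y$, and put

$$
b_L=\mathbf 1\{\text{one of }|w|,|z|,|Z|\text{ lies in }[L,6L]\}+\min\big(|y_\xi|/L,\;L/|y_\xi|\big),
$$

$$
\mathfrak d=|Y_s|^2+|Y_\xi|^2+|Y_{\xi\xi}|^2+y_{s\xi}^2 .
$$

Since $\sum_Lb_L\le C$, the bound (4.3) gives $\sum_L\lim_n[b_L\mathfrak d]<\infty$. So $[b_L\mathfrak d]$ is negligible.

Define $S=\theta_L(w)w_\xi+\theta_L(z)z_\xi$. By (4.1), (4.3), and (6.9), up to a negligible term,

$$
\iint\big(\eta_L(U_M^n)\varphi_t+q_L(U_M^n)\varphi_x\big)\,dx\,dt=\tfrac12[SR]+\tfrac12[Su_\xi]. \tag{6.11}
$$

We show that each term on the right is at least $-C\delta$, up to a negligible error, with $C$ independent of $M$.

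**2. The term $[SR]$.** Replacing $R$ by $R^\flat$ costs at most $C\delta$ in the limit. Write

$$
S=\big(\theta_L(w)+\theta_L(z)\big)u_\xi+c\big(\theta_L(w)-\theta_L(z)\big)y_\xi .
$$

By (6.3) and (4.3), $\|\sqrt{\mathfrak h}\|_I$ is bounded in $n$. Since $|\theta_L(w)-\theta_L(z)|\le C|y|/L$, the second part of $S$ contributes at most $CL^{-1}\|y_\xi\|\|\sqrt{\mathfrak h}\|_I$.

In the first part, replace $u_\xi$ by $y_s$, with an error $o(1)$. By (6.3),

$$
y_sR^\flat\ge\partial_s\min(\mathfrak h,L)-CL^{-1/2}|y_s|\sqrt{\mathfrak h}.
$$

Integrate by parts in $s$. The derivative of $\theta_L(w)+\theta_L(z)$ is at most $C|Y_s|/L$, and $\min(\mathfrak h,L)\le\sqrt{L\mathfrak h}$. So the first part contributes at least $-CL^{-1/2}\|Y_s\|\|\sqrt{\mathfrak h}\|_I-o(1)$, which is negligible.

**3. The term $[Su_\xi]$: moderate stretch or large gradient.** Put $m=1-\theta_L(Z)$. If $m\ne1$ and $\theta_L(w)\ne\theta_L(z)$, then $L\le\max(|w|,|z|)\le6L$. The formula for $S$ in Step 2 therefore gives

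$$
(1-m)Su_\xi\ge-Cb_L\mathfrak d .
$$

It remains to treat $[m\theta_L(z)z_\xi u_\xi]$, since the term with $w$ is handled in the same way.

Let $\Theta(z)=\int_0^z\theta_L$, so that $|\Theta|\le2L$. Let $\iota=\theta_L(y_\xi)$. Then

$$
\big[m(1-\iota)\theta_L(z)z_\xi^2\big]=-\big[\Theta(z)\,\partial_\xi\big(m(1-\iota)z_\xi\big)\big]+o(1).
$$

When the derivative falls on $m$ or $\iota$, the integrand is bounded by $Cb_L\mathfrak d$. For the remaining term, Lemma A.3 gives

$$
m|z_{\xi\xi}|\le C|Y_{\xi\xi}|+Ce^{-L/C}y_\xi^2 ,
$$

and we have $L(1-\iota)\le b_L|y_\xi|$. So the whole expression is negligible. By the Cauchy–Schwarz inequality, $[m(1-\iota)\theta_L(z)z_\xi u_\xi]$ is negligible too.

**4. The term $[Su_\xi]$: large stretch and moderate gradient.** Put $\Omega=m\,\iota\,\theta_L(z)$. Since $u_\xi=\frac12(w_\xi+z_\xi)$,

$$
z_\xi u_\xi\ge\tfrac12w_\xi z_\xi=\tfrac12\big(u_\xi^2-\tau'(y)y_\xi^2\big).
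$$

Up to terms containing $e_1$, equation (4.1) gives

$$
u_\xi^2-\tau'(y)y_\xi^2=(z_\xi y_s-z_sy_\xi)+y_\xi y_{s\xi}+y_\xi R_\xi .
$$

We multiply by $\Omega$ and integrate each of the three terms by parts.

For the first term,

$$
\Omega(z_\xi y_s-z_sy_\xi)=m\iota\big(\partial_\xi(\Theta y_s)-\partial_s(\Theta y_\xi)\big).
$$

Moving the derivatives onto $m\iota$ leaves an integrand bounded by $Cb_L\mathfrak d$.

For the second, write $\iota\,y_\xi y_{s\xi}=\partial_s\Xi(y_\xi)$, where $\Xi(a)=\int_0^ab\,\theta_L(b)\,db$. Since $|\Xi(a)|\le2L|a|$, moving the derivative onto $m\theta_L(z)$ again leaves $Cb_L\mathfrak d$.

The third term gives $-[R\,\partial_\xi(\Omega y_\xi)]$. Here

$$
|\partial_\xi(\Omega y_\xi)|\le C\big(|Y_\xi|+|y_{\xi\xi}|\big)\mathbf 1_{\{|Z|\ge L\}} .
$$

On $\{|Z|\ge L\}$ we have $|R^\flat|\le C\sqrt{\mathfrak h}/L$, so the contribution of $R^\flat$ is negligible. The contribution of $R-R^\flat$ is at most $C\delta$, by the choice of $M$.

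**5. Passage to the limit.** By (6.10), Proposition 5.1, and the $L^2$-bound on $U^n_M$, replacing $U^n_M$ by $U$ in (6.11) causes an error $O(L^{-1})$ as $n\to\infty$. The pairs $(\eta_L,q_L)$ grow at most quadratically, uniformly in $L$. Letting $L\to\infty$ and using dominated convergence, we obtain

$$
\iint\big(\mathcal E(U)\varphi_t-p\,\tau(r)\varphi_x\big)\,dx\,dt\ge-C\delta .
$$

Since $\delta$ is arbitrary, (2.7) holds. ∎

### 6.4. Completion of the Proof of Theorem 2.1

**1. Block averages.** Let $g$ be $1$-Lipschitz. Apply Lemma 3.2 to the vector of its block averages, with $m=Cn/l_n$. In mean square in $L^2(dt\,dx)$, the function $g^n$ differs by $O(N^{-1}+l_n^{-1})$ from the block average of $\hat g(\bar r(\lambda_j),\mu_j)$.

By (3.6) and Proposition 5.1, the step function with values $(\bar r(\lambda_j),\mu_j)$ converges to $U$ in $L^q$ in probability. Since $\hat g$ is Lipschitz and $l_n/n\to0$, we conclude that $g^n\to\hat g(U)$ in $L^q$ in probability. In particular, $\bar U^n\to U$. The initial subsequence was arbitrary, so parts 1 and 3 follow.

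**2. Energy bound.** Let $\phi=(\phi_1,\phi_2)$ be a pair of trigonometric polynomials, and put $G_*(\phi)=G(\phi_1)+\frac12\phi_2^2$. Define

$$
\mathcal G_n=\sum_j\big(\phi(j/n)\cdot\omega_j(Nt)-G_*(\phi(j/n))\big).
$$

For the stationary chain, $e^{\mathcal G_n}$ has mean one. Since $f_0\le e^{nX_n}$, it follows that $\mathbb Ee^{\mathcal G_n-nX_n}\le1$. Markov's inequality and (4.2) give

$$
\int\big(\phi\cdot U(t)-G_*(\phi)\big)dx\le X\qquad\text{almost surely}.
$$

Take countable dense sets of $\phi$ and $t$, and use continuity in $H^{-2}$. As $\mathcal E$ is the Legendre transform of $G_*$, we get

$$
\sup_{t\le T}\int\mathcal E(U(t))\,dx\le X,\qquad\mathbb EX\le\liminf_nH_n/n\le C_0 .
$$

Thus $U$ is bounded, and hence weakly continuous, in $L^2$. With Propositions 5.1 and 6.2, this proves part 2.

**3. Initial energy.** Under the hypothesis of part 4, we have $\mathbb EX\le\int\mathcal E(U_0)\le X$. So $X=\int\mathcal E(U_0)$ almost surely. Weak continuity and uniform convexity of $\mathcal E$ then give $U(t)\to U_0$ in $L^2$. ∎

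## Appendix A. Some Analytic Results

**Lemma A.1** ([BGL, L]). *Let $\gamma\propto e^{-\mathcal H}$ be a probability measure on a Euclidean space, with $\nabla^2\mathcal H\ge c>0$. Then*

$$
\operatorname{Var}_\gamma(g)\le\frac1c\int|\nabla g|^2d\gamma,\qquad\frac c2\,\mathcal W_2^2(f\gamma,\gamma)\le\int f\log f\,d\gamma\le\frac1{2c}\int\frac{|\nabla f|^2}f\,d\gamma ,
$$

*where $\mathcal W_2$ is the quadratic Wasserstein distance. If a functional $\Phi$ on a Gaussian space is $\ell$-Lipschitz for the Cameron–Martin norm, then $\mathbb P(\Phi>\mathbb E\Phi+\delta)\le e^{-\delta^2/(2\ell^2)}$.*

**Lemma A.2** (Murat's lemma and the div-curl lemma [T]). *For $i=1,2$, let $(\eta_i^n,q_i^n)$ converge weakly-$*$ in $L^\infty$ to $(\eta_i,q_i)$ on a planar domain. Suppose that $\partial_t\eta_i^n+\partial_xq_i^n$ is the sum of a sequence precompact in $H^{-1}_{\rm loc}$ and a sequence bounded in $L^1_{\rm loc}$. Then $\eta_1^nq_2^n-\eta_2^nq_1^n\to\eta_1q_2-\eta_2q_1$ in distributions.*

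**Lemma A.3.** *For some $\delta>0$, the function $\kappa$ extends holomorphically to $|\operatorname{Im}Z|<\delta$ and satisfies $|\kappa(Z)|\le Ce^{-\delta|\operatorname{Re}Z|}$ there. Moreover, $\kappa\not\equiv0$.*

*Proof.* For real $\lambda$, define $r_\lambda$ by $V'(r_\lambda)=\lambda$, and put

$$
V_\lambda(\rho)=V(r_\lambda+\rho)-V(r_\lambda)-\lambda\rho,\qquad I_\lambda(\zeta)=\int e^{\zeta\rho-V_\lambda(\rho)}d\rho .
$$

The functions $G(\lambda+\zeta)$ and $\log I_\lambda(\zeta)$ differ by an affine function of $\zeta$. Since $c_1\rho^2\le2V_\lambda\le c_2\rho^2$, we have $|I_\lambda(\zeta)/I_\lambda(0)-1|\le\frac12$ on a complex disc of radius independent of $\lambda$. So $G$ extends holomorphically to a strip on which $G''$ and $G'''$ are bounded.

By (2.1), as $\lambda\to\pm\infty$,

$$
\big|V_\lambda(\rho)-\tfrac12V''_\pm\rho^2\big|\le C\rho^2e^{-\gamma|r_\lambda|/2}\qquad\text{for }|\rho|\le|r_\lambda|/2 .
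$$

Therefore, uniformly for $|\zeta|\le1$,

$$
I_\lambda(\zeta)=(2\pi/V''_\pm)^{1/2}e^{\zeta^2/(2V''_\pm)}+O(e^{-|\lambda|/C}).
$$

Cauchy's estimate shows that $G'''$ decays exponentially in a smaller strip.

In the variable $\lambda=\tau(r)$,

$$
\frac{dZ}{d\lambda}=(G'')^{1/2},\qquad\kappa=-\frac{G'''}{4(G'')^{3/2}} .
$$

On a sufficiently narrow strip, $\operatorname{Re}(G'')^{1/2}$ has a positive lower bound. So $\lambda\mapsto Z$ is bi-Lipschitz there, and its image contains a strip. This proves the first assertion. If $\kappa\equiv0$, then $G$ is quadratic, so $\pi_0$ is Gaussian and $V$ is quadratic, which was excluded. ∎
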